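# The roughening transition of the three-dimensional integer-valued random-field Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** The integer-valued Gaussian free field on $\mathbb Z^3$ in an i.i.d. Gaussian random field is known to be localized at weak disorder and low temperature. Dario, Harel and Peled conjectured that it delocalizes at strong disorder. We prove this at every temperature, including zero. We also prove delocalization for any positive disorder strength at high enough temperature. In both regimes the heights in a box of side $N$ are of order $N^{1/2}$, and the scaling limit is a bi-Laplacian Gaussian field.

## 1. Introduction

Let $\Lambda_N=\{-N,\dots,N\}^d$ and let $(\eta_x)$ be i.i.d. centred random variables. For $\phi$ vanishing outside $\Lambda_N$, set
$$
\mathcal H(\phi)=\frac12\sum_{\{x,y\}:\,x\sim y}(\phi_x-\phi_y)^2-\lambda\sum_x\eta_x\phi_x .
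$$
We study the measure proportional to $e^{-\beta\mathcal H}$ on **integer-valued** $\phi$, and write $\langle\cdot\rangle$ for its expectation. For $\beta=\infty$ we take the almost surely unique ground state. Let $u_N$ solve $-\Delta u_N=\eta$ in $\Lambda_N$ and vanish outside.

### Previous results

For real heights and uniformly convex interactions, this is model A of Cotar and Külske [CK]. They proved uniqueness of the shift-covariant gradient Gibbs measures for $d\ge3$. Dario, Harel and Peled [DHP] showed that the real heights delocalize exactly when $d\le4$, at every disorder strength. Dario [D] proved convergence of the gradients to the thermodynamic limit for $d\ge4$.

For integer heights, the disorder competes with pinning by the lattice. Without disorder, the model on $\mathbb Z^3$ is localized at every temperature [GM]. With disorder, [DHP] proves:

* delocalization for $d=1,2$ and all $\lambda>0$ (Theorem 4 there);
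* localization, $\sup_N\mathbb E\langle\phi_0^2\rangle<\infty$, for $d\ge3$, Gaussian $\eta$, small $\lambda$ and large $\beta$ (Theorem 5 there).

Strong disorder and high temperature were left open for $d\ge3$. Section 7.1 of [DHP] conjectures a roughening transition in $d=3$, with delocalization at least at low temperature and strong disorder; see also [BGP].

Physicists predicted disorder-driven roughening for related interfaces [BG, EN]. The rigorous results for those interfaces in $d\geq 3$ concern the localized side [BK, BGP]. Recently, delocalization and a central limit theorem were proved for a one-dimensional long-range version of the model, in a regime where they hold for every $\lambda>0$ [CDFL].

### Results

**Theorem 1.** *Let $d=3$ and let the $\eta_x$ be standard Gaussian. There are absolute constants $C,c,\varepsilon>0$ with the following property. If $\beta\in(0,\infty]$ and*
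$$\lambda\ge Ce^{-c/\beta},$$
*then there is $a=a(\lambda,\beta)\in[\frac12,2]$ such that, for all large $N$, under the joint law of $(\eta,\phi)$,*
$$
\mathbb P\Big(\max_{x}\Big|\phi_x-\frac\lambda a\,u_N(x)\Big|>\lambda N^{1/2-\varepsilon}\Big)\le N^{-10}. \tag{1.1}
$$
*Consequently $N^{-1/2}\phi_{\lfloor Nx\rfloor}$ converges in law, in the uniform norm, to $\frac\lambda a\int\mathcal G(x,y)\,\mathcal W(dy)$. Here $\mathcal G$ is the Dirichlet Green function of $(-1,1)^3$ and $\mathcal W$ is white noise. Moreover,*
$$
\frac1N\,\mathbb E\langle\phi_0^2\rangle\longrightarrow\frac{\lambda^2}{a^2}\int\mathcal G(0,y)^2\,dy>0 .
$$

Together with the localization theorem of [DHP], this proves the conjectured transition in $\lambda$ at low temperature. It also proves a transition in the temperature at each small $\lambda>0$, which the pure model does not have. We do not show that the transition point is unique.

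For a special class of laws there is a short exact argument, which also covers $d=4$. The case of Gaussian disorder in $d=4$ remains open.

**Proposition 2.** *Suppose that $\eta_0$ has finite variance and that its characteristic function vanishes outside $[-1,1]$. If $\lambda>2d/\pi$, then $\mathbb E\langle\phi_0^2\rangle\ge\lambda^2\,\mathbb E\,u_N(0)^2$ for all $\beta$ and $N$. The right side is of order $N$ for $d=3$ and of order $\log N$ for $d=4$.*

### Outline

We compare $\phi$ with a Gaussian field $w$ solving $-a\Delta w=\lambda\eta$. At scale $r$, this field has size $\lambda r^{1/2}$ and energy $\lambda^2r^2$. We show by induction that $\phi-w$ has relative size at most $r^{-0.01}$.

Under this hypothesis, inserting a local mass term costs a relative energy of only about $r^{-0.02}$. The massive problem is local, so its disorder average has a Taylor expansion. Only one coefficient fails to contract under a change of scale, and we control it by the choice of $a$. The averaged energy is then known to relative precision $r^{-0.019}$ (Section 4).

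It follows that the noise at scales below $L^{0.995}$ produces relative energy fluctuations smaller than $L^{-0.021}$ at scale $L$. This noise can still absorb a shift of $w$ of relative size nearly $L^{-0.01}$. Convexity then gives a height bound better than $L^{-0.01}$ (Section 5). A resampling argument prevents rare bad regions from accumulating (Section 6).

The idea of bounding heights by the energy fluctuations under a shift comes from [DEHP], where the shift is an exact symmetry. The choice of $a$ follows the nested-interval method of Bleher and Sinai [BS]. The resampling is that of Moser and Tardos [MT].

## 2. Setting

### 2.1 Conventions

Let $d=3$ and $a\in[\frac12,2]$. We assume $\beta<\infty$ until the end of Section 8. A *scale* is a power of $2$. We write $Q(R)=\mathbb Z^3\cap[-R,R]^3$. The inner product $(\cdot,\cdot)$ and the norms $|\cdot|_q$ use counting measure. Fix
$$
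\alpha=10^{-6},\qquad\sigma=10^{-5},\qquad\gamma=10^{-4},
$$
$$
W_r=\lambda r^{0.49},\qquad M_r=r^\sigma W_r,\qquad T_r=\lambda r^{0.41},\qquad e_r=r^{-0.019}.
$$
Put $\hat L=L\lceil\log L\rceil^2$ and $\mathbb T_L=(\mathbb Z/20\hat L\mathbb Z)^3$.

We write $X\lesssim Y$ for $|X|\le CY$. On $\mathbb T_L$ we write $X\prec Y$, or $X=O_\prec(Y)$, for $|X|\le C(\log L)^CY$. A number or a probability is *negligible* if it is at most $Ce^{-c\log^2L}$. Constants never depend on $\lambda,\beta,a$.

We will choose a large absolute constant $p$, and then a large absolute constant $s_0$. Exponents denoted by $C$ do not depend on $p$. Let $\theta=C_0e^{-c_0/\beta}$ be the constant in Lemma 2.2(a) below. We assume that some scale $s\ge s_0$ satisfies
$$
\lambda\ge s^{-1/1000},\qquad\beta\ge s^{-1/1000},\qquad\theta\le\lambda s^{-400}. \tag{2.1}
$$
The hypothesis of Theorem 1 implies this: take the least scale $s\ge s_0\exp\big(c_0/(800\min(\beta,1))\big)$.

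For $0<m\le1$ let
$$A_m=-a\Delta+m^2,\qquad G_m=A_m^{-1},\qquad \mathring A_m=-\Delta+m^2 .$$
The kernel $m^2G_m$ is a probability kernel. We use the standard estimates
$$
|\nabla G_m|_1\lesssim m^{-1},\qquad|\nabla^2G_m|_1\lesssim\log(2/m),\qquad\sum_{|x|>R}m^2G_m(x)\lesssim e^{-cmR}. \tag{2.2}
$$
The operators $\Delta\mathring A_m^{-1}$ and $A_m\mathring A_m^{-1}$ are bounded on $\ell^\infty$, uniformly in $m$.

### 2.2 Estimates valid for every external field

Consider integer-valued Gibbs measures in a finite set $D$, with energy $\frac12|\nabla\phi|_2^2+\sum_xP_x(\phi_x)$ and convex differentiable potentials $P_x$.

**Lemma 2.1 (comparison).** *Let $\phi,\tilde\phi$ have potentials $P,\tilde P$ and boundary values $g,\tilde g$.*

*(a) If $g\le\tilde g$ and $P_x'\ge\tilde P_x'$ on $(-\infty,Y_x]$ for all $x$, then $\phi$ conditioned on $\{\phi\le Y\}$ is stochastically dominated by $\tilde\phi$.*

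*(b) If $P_x'\ge\tilde P_x'$ everywhere, there is a coupling with $\phi\le\tilde\phi+\max_{\partial D}(g-\tilde g)_+$.*

*Proof.* The gradient energy is submodular, so (a) is Holley's inequality [H]. Raising $\tilde\phi$ by a nonnegative integer decreases the derivatives of its potentials. Hence (a) implies (b). ∎

Now let $L\ge s$ and $m\in[1/L,1]$. Consider the energy $\frac12(\phi,\mathring A_m\phi)-(h,\phi)$ on $\mathbb T_L$, and denote the thermal mean by $\bar\phi_h$.

**Lemma 2.2.** *For all functions $h,b$ and all $t\ge1$:*

*(a) $|\mathring A_m\bar\phi_h-h|_\infty\le\theta:=C_0e^{-c_0/\beta}$. This part holds for every $L$.*

*(b) The thermal probability of $|\phi-\bar\phi_h|_\infty>tT_L$ is at most $L^{-100t}$.*

*(c) $|\bar\phi_{h+A_mb}-\bar\phi_h|_\infty\prec L^{2/5}(1+|b|_1)$.*

*Proof.* For a set $S$, condition on the coset $\phi+\mathbb Z1_S$. The conditional law is a one-dimensional discrete Gaussian. Its mean increases with its centre and equals the centre on $\frac12\mathbb Z$, so the two differ by at most $\frac12$. Thus
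$$|(1_S,\mathring A_m\bar\phi_h-h)|\le\tfrac12(1_S,\mathring A_m1_S).$$
For a single site, Poisson summation improves this to (a).

Integrating over level sets gives $|(k,\mathring A_m\bar\phi_h-h)|\le\frac12|\nabla k|_1+\frac12m^2|k|_1$ for every $k$. Take $k$ to be a gradient of the kernel of $\mathring A_m^{-1}$. By (2.2),
$$
|\nabla(\bar\phi_h-\mathring A_m^{-1}h)|_\infty\lesssim\log L. \tag{2.3}
$$

Let $\beta\Gamma(h)$ be the logarithm of the partition function. Then $\Gamma$ is convex with gradient $\bar\phi_h$. By Chernoff's bound, for any $j$,
$$
(j,\phi-\bar\phi_h)\le(j,\bar\phi_{h+j}-\bar\phi_h)+u/\beta \tag{2.4}
$$
with probability at least $1-e^{-u}$. We use two choices of $j$.

* Let $j=\delta_x-\delta_{x'}$ with $x\sim x'$. By (2.3), the first term on the right of (2.4) is $\lesssim\log L$.
* Let $j=\pm L^{-8/5}1_B$, where $B$ is a cube of side $\lceil L^{2/5}\rceil$, so $|j|_1\asymp L^{-2/5}$. The mean is monotone in $h$, and $\bar\phi_{h+km^2}=\bar\phi_h+k$ for $k\in\mathbb Z$. Hence $|\bar\phi_{h+j}-\bar\phi_h|_\infty\le2L^{2/5}$.

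These bound the gradients and the cube averages of $\phi-\bar\phi_h$. With probability at least $1-L^4e^{-u}$ we get $|\phi-\bar\phi_h|_\infty\lesssim L^{2/5}(\log L+u/\beta)$. With $u=104\,t\log L$ and (2.1), this gives (b).

For (c), let $h'=h+A_mb$ and use the second choice of $j$. By (a), $|A_m(\bar\phi_{h''+j}-\bar\phi_{h''})|_\infty\lesssim1$ for every $h''$. Therefore
$$
(j,\bar\phi_{h'})\le\Gamma(h'+j)-\Gamma(h')\le\Gamma(h+j)-\Gamma(h)+C|b|_1\le(j,\bar\phi_{h+j})+C|b|_1 .
$$
So the cube averages of $\bar\phi_{h'}-\bar\phi_h$ are $\lesssim L^{2/5}(1+|b|_1)$. Now use (2.3) and $|\mathring A_m^{-1}A_mb|_\infty\lesssim|b|_\infty$. ∎

### 2.3 The Gaussian field

Let $\omega\in[0,12]$ be the Fourier symbol of $-\Delta$. The next construction follows Bauerschmidt [B] and Schweiger [S].

**Lemma 2.3.** *For each scale $r\ge1$ there is $g_r:\mathbb Z^3\to\mathbb R^{10}$, supported in $Q(r)$, with $|\nabla^kg_r|\le C_kr^{-1-k}$ for all $k\ge0$. The function $|\hat g_r|^2$ depends only on $\omega$, and*
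$$
\sum_r|\hat g_r|^2=\omega^{-2},\qquad\sum_{r\le R}|\hat g_r|^2\asymp(\omega+R^{-2})^{-2}.
$$

*Proof.* Write $\omega=12\sin^2(\vartheta/2)$ with $\vartheta\in[0,\pi]$. Fix an even Schwartz function $\varphi\ge0$ with $\varphi(0)>0$ and Fourier support in $(-1,1)$. By Poisson summation, $\Pi_t=\sum_{n\in\mathbb Z}\varphi(t(\vartheta-2\pi n))$ is a polynomial in $\omega$ of degree less than $t$. The identity
$$
\sin^{-4}(\vartheta/2)=16\sum_n(\vartheta-2\pi n)^{-4}+\tfrac83\sum_n(\vartheta-2\pi n)^{-2}
$$
gives $\omega^{-2}=\int_0^\infty(c_1t^3+c_2t)\Pi_t\,dt$ with $c_1,c_2>0$.

Let $\mathcal C_r$ be the integral over $(r/2,r]$, or over $(0,1]$ if $r=1$. It is nonnegative on $[0,12]$. By the Markov–Lukács theorem, $\mathcal C_r=q_1^2+\omega(12-\omega)q_2^2$ with polynomials $q_1,q_2$, both terms having degree at most $r$. Since
$$\omega(12-\omega)=\sum_{i,j}|e^{\mathrm ik_i}-1|^2|e^{\mathrm ik_j}+1|^2,$$
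this writes $\mathcal C_r=|\hat g_r|^2$ with ten components.

The derivative bounds and the upper bound follow from $\mathcal C_r\le C_nr^4(1+r\vartheta)^{-n}$, valid for all $n$. The lower bound follows from $\Pi_t\ge\varphi(t\vartheta)$. ∎

On $\mathbb Z^3$ or on a torus, let $\xi_r(x)$ be independent standard Gaussian vectors in $\mathbb R^{10}$. Set
$$w_r=\frac\lambda a\,g_r*\xi_r,\qquad w_{\le R}=\sum_{r\le R}w_r .$$
The lower bound in Lemma 2.3 has the following consequence on a torus.

> **(CM)** Any function $b$ can be added to $w_{\le R}$ by translating $(\xi_r)_{r\le R}$ by a vector of Euclidean norm $\lesssim\lambda^{-1}|A_{1/R}b|_2$.

A translation of norm at most $1$ turns an event of probability $q$ into one of probability at most $2\sqrt q$.

For each $r\le L$, tile $\mathbb T_L$ by cubes $B$ of side $r$. Let $\Xi$ be the maximum of $1$, of $|\xi|_\infty$, and of all the numbers $r^{k-1/2}|\nabla^kg_r*(\xi_r1_B)|_\infty$ with $k\le10^5$. It is controlled by polynomially many Gaussians of bounded variance. So $\{\Xi>\log L\}$ is negligible, and $|\nabla^kw_r|\lesssim\lambda r^{1/2-k}\Xi$.

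We measure smooth backgrounds by
$$
\|v\|_r=\max_{k=1,2,3}\lambda^{-1}r^{k-1/2}|\nabla^kv|_\infty .
$$
Note that $\|v\|_r\le(r/L)^{1/2}\|v\|_L$ for $r\le L$. A function $v$ on $\mathbb T_L$ is *tame* if $\|v\|_L\le\log^2L$.

### 2.4 The auxiliary model

Given a *reference surface* $w$, a *force* $f$ and a mass $m$ on $\mathbb T_L$, put $\psi=\phi-w$ and
$$
E(\phi)=\tfrac{1-a}2|\nabla\phi|_2^2+\tfrac12(\psi,A_m\psi)-(f,\psi).
$$
Up to a constant, this is the model of Lemma 2.2 with $h=A_mw+f$. In the notation of Lemma 2.1,
$$
P_x'(w_x+\tau)=m^2\tau+a\Delta w_x-f_x. \tag{2.5}
$$
Define
$$
U_f(w)=\beta^{-1}\log\sum_\phi e^{-\beta E(\phi)},\qquad y=\langle\psi\rangle,\qquad F=A_my-f .
$$
The gradients of $U$ in $f$ and in $w$ are $y$ and $F$, respectively. Jensen's inequality gives
$$
U_f(w+b)-U_f(w)\ge(F,b)-\tfrac12(b,A_mb). \tag{2.6}
$$
Lemma 2.2(a) gives
$$
\mathring A_my=f+(1-a)\Delta w+O(\theta). \tag{2.7}
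$$
In particular, $y$, $F$ and the increments of $U$ obey bounds polynomial in $L$ and in the data. We use these *crude bounds* on exceptional events.

Unless stated otherwise, $m=1/L$. Call $f$ *admissible* if $|f|_\infty\le M_L/L^2$, and set
$$
Z_L(w)=\sup_{f\text{ admissible}}|y-G_mf|_\infty .
$$

**Localization.** Let $\chi_r$ be a smooth cutoff at scale $\hat r$, equal to $1$ on $Q(4\hat r)$ and to $0$ outside $Q(5\hat r)$. We take it invariant under the symmetries of the cube. Put $\mathcal L_ru=\chi_r\,(u-u(0))$, so that $\|\mathcal L_ru\|_r\lesssim\|u\|_r$.

Suppose $w=w_{\le r}+u$ on a much larger torus. Define a function on $\mathbb T_r$ by
$$
w^{r,x}=\tilde w_{\le r}+\mathcal L_r\big(u(x+\cdot)\big).
$$
Here $\tilde w_{\le r}$ is built on $\mathbb T_r$ from the variables $\xi_{r'}(x+\cdot)$, $r'\le r$, in a fundamental domain centred at $0$. On $Q(4\hat r)$, the functions $w^{r,x}$ and $w(x+\cdot)$ differ by a constant. Call $x$ *$r$-good* if $Z_r(w^{r,x})\le W_r$.

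**The marginal coefficient.** Given a scale $r$, let $\ell$ be the largest scale at most $r^{1-\gamma}$. Put $K=r/\ell$ and $\mu=1/\ell$, and let $\rho$ be the uniform probability on $Q(\ell)$.

Let $\Psi(u)=\mathbb E[\rho*y(0)]$, computed on $\mathbb T_\ell$ with reference surface $w_{\le\ell}+u$ and $f=0$. With $z=\sum_{\ell<r'\le r}w_{r'}$ on $\mathbb Z^3$, set
$$
\Phi(v)=\mathbb E\,\Psi\big(\mathcal L_\ell(z+v)\big).
$$
The function $\Phi$ is smooth and odd. It is invariant under adding constants and under the symmetries of the cube. Hence it vanishes on affine functions, and there is a number $\kappa_r$ such that
$$
D\Phi(0)[q]=-\kappa_r\,\ell^2\Delta q\qquad\text{for every quadratic form }q. \tag{2.8}
$$
By dominated convergence, $\kappa_r$ is continuous in $a$.

### 2.5 The induction

**Proposition 2.4.** *Under (2.1) there is $a$ such that, for every scale $r\ge s$ and every deterministic tame $v$ on $\mathbb T_r$,*
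$$
\mathbb P\big(Z_r(w_{\le r}+v)>W_r\big)\le r^{-p}, \tag{I}
$$
$$
\operatorname{Var}U_0(w_{\le r}+v)\le(r^\alpha e_r\lambda^2r^2)^2, \tag{II}
$$
$$
|\kappa_r|\le e_r. \tag{III}
$$

In Sections 3–6 we fix $a$ and a scale $\bar L>s^{200}$, and assume (I)–(III) for $s\le r<\bar L$. Let $r_0$ be the largest scale at most $\bar L^{1/100}$. The letter $L$ denotes any scale in $(r_0,\bar L]$. Let $r_*$ be the least scale at least $L^{0.9}$, and $r^*$ the largest scale at most $L^{1-\alpha}$.

## 3. Regularity from smaller scales

**Lemma 3.1.** *Let $L^{0.89}\le r\le r^*$, $\nu=1/r$, and let $x$ be $r$-good. Consider the model on $\mathbb T_L$ with mass $m\in[1/L,\nu]$ and any force $f$. For $c\in\mathbb R$ put*
$$J=f-m^2y+\nu^2(y-c).$$
*Suppose that $y-c\le M_r/2$ and $J\le\nu^2M_r/2$ on $x+Q(4\hat r)$. Then*
$$
y(x)-c\le\sum_{x'\in Q(\hat r)}G_\nu(x')\max\{J(x+x'),-\nu^2M_r/2\}+2W_r .
$$
*The mirror statement, with all signs reversed, also holds.*

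*Proof.* Take $x=0$. We build an upper barrier from the model on $\mathbb T_r$ with reference surface $w^{r,0}$ and the admissible force
$$
\tilde f=\max\{J,-\nu^2M_r/2\}+\nu^2T_L\ \text{ on }Q(\hat r),\qquad\tilde f=\nu^2M_r\ \text{ elsewhere}.
$$
Raise it by an integer so that its reference surface on $Q(4\hat r)$ is $w+c'$, with $c'\in[c,c+1)$.

We compare the two models in $D=Q(3\hat r)$. There $\tilde f\ge J+\nu^2T_L$. By (2.5), at height $w+\tau$ with $\tau\le y+T_L$,
$$
P'-\tilde P'\ge(\nu^2-m^2)(y-\tau)+\nu^2T_L\ge0 .
$$

By Lemma 2.2(b), with probability close to $1$ the original surface is within $T_L$ of $w+y$. Since $0$ is $r$-good, the barrier is likewise within $W_r+T_L$ of $w+c'+G_\nu\tilde f$. On $\partial D$ we have $G_\nu\tilde f=(1-o(1))M_r$ by (2.2), so such boundary values are ordered.

Fix boundary values for which both concentration events have conditional probability at least $0.9$. Lemma 2.1(a), with $Y=w+y+T_L$, gives
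$$y(0)-T_L\le c'+G_\nu\tilde f(0)+W_r+T_L .$$
The claim follows from (2.2) and $1+T_L=o(W_r)$. ∎

Apply the lemma with $m=\nu$, $f=0$ and $c=y(x)$, at a maximum of $y$. Apply its mirror at a minimum. We obtain:
$$
\text{if all sites are $r$-good, the model with $m=1/r$, $f=0$ has }|y|_\infty\le3W_r. \tag{3.1}
$$

Call a function $w$ on $\mathbb T_L$ *regular* if, for $m=1/L$ and all admissible $f$,
$$
|y-G_mf|_\infty\le C_1L^{2\alpha}W_L, \tag{3.2}
$$
$$
|y(x)-y(x')|\le C_1\big(L^{2\alpha}W_n+M_Ln/L\big)\quad\text{whenever }n\ge\max(r_*,|x-x'|_\infty), \tag{3.3}
$$
$$
|G_{1/r_*}F|_\infty\le3W_{r_*}. \tag{3.4}
$$
Here $C_1$ is an absolute constant, fixed by the next proof.

**Lemma 3.2.** *If every site is $r$-good for every scale $r\in[r_*,r^*]$, then $w$ is regular.*

*Proof.* First lower $m$ continuously from $1/r_*$ to $1/L$ with zero force. Then increase the force linearly to a given admissible one. We claim that along this path
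$$
|y-G_mf|_\infty\le M_{1/m}/8,\qquad|y(x)-y(x')|\le M_r/4 \tag{3.5}
$$
for all scales $r\in[r_*,r^*]$ and $|x-x'|_\infty\le4\hat r$. This holds initially by (3.1). Since $y$ is continuous along the path, it suffices to show that (3.5) implies its strict version.

Assume (3.5), and let $r'$ be the largest scale at most $\min(r^*,1/m)$. For $r_*\le r\le r'$, apply Lemma 3.1 and its mirror with $c=y(x)$. By (3.5), $|J|\le\nu^2M_r/2$ on $x+Q(4\hat r)$. Also $G_\nu J(x)=-G_\nu F(x)$. Bounding the tail by (2.2), we get $|G_{1/r}F|_\infty\le3W_r$.

The resolvent identity gives
$$
y-G_mf=G_{1/r_*}F+\sum_{r_*\le r<r'}\frac3{4r^2}\,G_{1/(2r)}G_{1/r}F+(r'^{-2}-m^2)\,G_mG_{1/r'}F .
$$
By (2.2), the term indexed by $r$ has size $\lesssim W_r$ and gradient $\lesssim W_r/r$. Since $1/(mr')\lesssim L^\alpha$, the last term has size $\lesssim L^{2\alpha}W_{r'}$ and gradient $\lesssim L^\alpha W_{r'}/r'$. Finally, $|\nabla G_mf|\lesssim M_L/L$.

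Summing gives $|y-G_mf|_\infty\lesssim L^{2\alpha}W_{r'}$ and (3.3). These imply (3.5) strictly, because
$$M_r\ge L^{9\alpha}W_r,\qquad M_Lr/L\le L^{-\alpha/2}M_r\qquad(r_*\le r\le r^*).$$
At the end of the path we have (3.2)–(3.4). ∎

Suppose $v$ is deterministic with $\|v\|_{r^*}\lesssim\log L$. Off a negligible event, all backgrounds in the localizations of $w_{\le r^*}+v$ are tame. Each is independent of the corresponding $\tilde w_{\le r}$. So (I) gives
$$
\mathbb P(w_{\le r^*}+v\text{ is irregular})\le L^{5-0.9p}. \tag{3.6}
$$
By the same argument, this bound holds for $w_{\le L}+v$ with $v$ tame.

## 4. Increments of the averaged free energy

Fix a scale $r\in[r_*,L]$, with $\ell,K,\mu,\rho,z$ as in Section 2.4. Then $L^{0.89}\le\ell\le r^*$. Put
$$S=\ell^\alpha e_\ell\,\lambda\ell^{1/2}.$$
Note that $T_L\le SK^{-3}$.

Let $\chi'$ be a smooth cutoff equal to $1$ on $Q(\hat\ell)$ and to $0$ outside $Q(2\hat\ell)$. On $\mathbb T_\ell$ define
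$$H=\lambda\ell^{1/2}K^{-3}\,\mu^2G_\mu(1-\chi').$$
Then $A_\mu H\ge0$. By (2.2), $H\le T_L$ on $Q(\ell)$, while on $\partial Q(3\hat\ell)$ we have $H\ge\frac12\lambda\ell^{1/2}K^{-3}\gg M_r$.

**Lemma 4.1.** *We have $\kappa_r\prec\ell^\alpha e_\ell$. If $\|v\|_r\prec1$, then*
$$
\mathbb E\,\Psi\big(\mathcal L_\ell(z+v)\pm H\big)=-\kappa_r\ell^2\Delta v(0)+O_\prec(SK^{-2}).
$$

*Proof.* On $\mathbb T_\ell$, let $\bar U(u)=\mathbb E\,U_0(w_{\le\ell}+u)$. Then $\Psi(u)=D\bar U(u)[G_\mu\rho]$.

Use (CM) to move derivatives onto the Gaussian density. By Cauchy–Schwarz, for $1\le k\le3$,
$$D^k\bar U(u)[u_1,\dots,u_k]\lesssim\big(\operatorname{Var}U_0(w_{\le\ell}+u)\big)^{1/2}\prod_i\lambda^{-1}|A_\mu u_i|_2 .$$
Since $|\rho|_2\lesssim\ell^{-3/2}$, hypothesis (II) gives, for tame $u$ and $k=1,2$,
$$
D^k\Psi(u)[u_1,\dots,u_k]\lesssim S\prod_i\lambda^{-1}|A_\mu u_i|_2. \tag{4.1}
$$

On $Q(6\hat\ell)$ write $v-v(0)=v^{(1)}+v^{(2)}+v^{(3)}$, the linear part, quadratic part and remainder of the discrete Taylor expansion. Consider the four functions $\mathcal L_\ell v^{(1)}$, $\mathcal L_\ell v^{(2)}$, $\mathcal L_\ell v^{(3)}$, $H$. In both $\lambda^{-1}|A_\mu\cdot|_2$ and $\|\cdot\|_\ell$, their sizes are respectively
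$$\prec K^{-1/2},\qquad\prec K^{-3/2},\qquad\prec K^{-5/2},\qquad\prec K^{-3}.$$
Off a negligible event $\|\mathcal L_\ell z\|_\ell\lesssim\log L$. So all the arguments of $\Psi$ that occur are tame, and the crude bounds handle the exceptional event.

Taylor's formula and (4.1) show that the expectation in the lemma equals
$$\Phi(v^{(1)})+D\Phi(0)[v^{(2)}]+O_\prec(SK^{-2}).$$
The first term vanishes. The second is $-\kappa_r\ell^2\Delta v^{(2)}$. Applying (4.1) to $q=|x|^2$ in (2.8) gives the bound on $\kappa_r$. That bound allows us to replace $\Delta v^{(2)}$ by $\Delta v(0)$, from which it differs by $O(|\nabla^3v|_\infty)$. ∎

**Proposition 4.2.** *Let $f$ be admissible. Let $v_0,v_1$ be deterministic functions on $\mathbb T_L$ with $\|v_i\|_r\le\log^3L$. Suppose that $b=v_1-v_0$ is supported in $x_0+Q(4r)$ and satisfies $|\nabla^kb|\le\lambda r^{1/2-k}\log^3L$ for $0\le k\le10^5$. Let $\pi_i$ be the probability that $w_{\le r}+v_i$ is irregular. Then*
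$$
\Big|\mathbb E\,U_f(w_{\le r}+v_1)-\mathbb E\,U_f(w_{\le r}+v_0)-\frac{\kappa_r}2\big(|\nabla v_1|_2^2-|\nabla v_0|_2^2\big)\Big|
\le r^{-\gamma/3}e_r\lambda^2r^2+\lambda^2L^C(\pi_0+\pi_1).
$$

*Proof.* By symmetry in $v_0,v_1$, it suffices to prove the lower bound. Put $v_t=v_0+tb$ and $w^t=w_{\le r}+v_t$. Let $\mathcal R$ be the event that $w^0$ is regular. By the crude bounds, its complement contributes at most $\lambda^2L^C$ times the sum of $\pi_0$ and a negligible number.

*Step 1: inserting a mass.* Work on $\mathcal R$. Let $D=x_0+Q(10r)$, and let $c$ be an integer nearest to $y(x_0)$, computed for $w^0$. By (3.2) and (3.3), on $D\cup\partial D$,
$$|y-c|\lesssim M_r,\qquad|m^2c-f|\lesssim M_r/r^2 .$$

The energy $E$ contains the single-site terms $V_x(\psi_x)$, where $V_x(\tau)=\frac12m^2\tau^2-f_x\tau$. In $D$, replace $V_x$ by
$$
\tilde V_x(\tau)=V_x(c)+\tfrac12\mu^2(\tau-c)^2+\mu^{-2}(m^2c-f_x)^2 .
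$$
Since $\mu^2\ge2m^2$, we have $\tilde V_x\ge V_x$.

Let $U^g$ and $\tilde U^g$ be the original and modified versions of $U_f$, with $\phi$ fixed to $g$ outside $D$. Sample $g$ from the original model with reference surface $w^0$. Jensen's inequality, applied first to $g$ and then inside $D$, gives
$$
\begin{aligned}
U_f(w^1)-U_f(w^0)&\ge\big\langle U^g(w^1)-U^g(w^0)\big\rangle\\
&\ge\big\langle\tilde U^g(w^1)-\tilde U^g(w^0)\big\rangle-\Big\langle\sum_{x\in D}(\tilde V_x-V_x)(\psi_x)\Big\rangle .
\end{aligned}
$$
By Lemma 2.2(b), the last average is $\lesssim r^3\mu^2M_r^2=K^2M_r^2r$.

Let $\tilde y_t$ be the mean of $\psi-c$ in the modified model with reference surface $w^t$, averaged over $g$. Differentiating in $t$ gives
$$
U_f(w^1)-U_f(w^0)\ge\int_0^1(A_\mu b,\tilde y_t)\,dt-CK^2M_r^2r. \tag{4.2}
$$

*Step 2: the massive model is local.* Fix $t$. Let $\mathcal A_t$ be the event that $Z_\ell((w^t)^{\ell,x}+jH)\le W_\ell$ for all $x$ and all $j\in\{0,\pm1\}$. By (I), its complement has probability at most $L^5\ell^{-p}$.

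Work on $\mathcal R\cap\mathcal A_t$. By (3.1), the model on $\mathbb T_L$ with reference surface $w^t$, mass $\mu$ and zero force has $|y|\le3W_\ell$. After being raised by $c$, it has the same potentials in $D$ as the modified model. Lemmas 2.1(b) and 2.2(b) therefore show that, in the modified model averaged over $g$,
$$
\Big\langle\big(\max_D|\psi-c|-CM_r\big)_+\Big\rangle\le T_L. \tag{4.3}
$$
On $\mathcal R\setminus\mathcal A_t$, the same comparison gives a crude bound on $\tilde y_t$.

Let $x\in x_0+Q(5r)$. Take the model on $\mathbb T_\ell$ with reference surface $(w^t)^{\ell,x}+H$ and zero force, and call its mean $y^+$. Centre it at $x$. Raise it by an integer so that its reference surface near $x$ is $w^t+c'+H(\cdot-x)$, with $c'\in[c,c+1)$.

This is an upper barrier in $x+Q(3\hat\ell)$. Indeed, the derivatives of its potentials are smaller than those of the modified model by $\mu^2(c'-c)+A_\mu H\ge0$. On the boundary $H\gg M_r$, so by (4.3) the expected excess in Lemma 2.1(b) is $\lesssim T_L$. A lower barrier, with mean $y^-$, is built in the same way from $-H$. Thus
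$$
\rho*y^-(0)-CT_L\le\rho*\tilde y_t(x)\le\rho*y^+(0)+CT_L .
$$
The expectations of $\rho*y^\pm(0)$ are given by Lemma 4.1. For $p$ large we obtain
$$
\mathbb E\big[1_{\mathcal R}\,\rho*\tilde y_t(x)\big]=-\kappa_r\ell^2\Delta v_t(x)+O_\prec(SK^{-2})+O(\lambda L^C\pi_0). \tag{4.4}
$$

*Step 3: summation.* Let $n=10^4$ and $\tilde b=\sum_{i=0}^{n-1}(1-\rho*)^iA_\mu b$. Then
$$A_\mu b=\rho*\tilde b+(1-\rho*)^nA_\mu b .$$
Since $\rho$ is symmetric and $b$ is smooth at scale $r$, each factor $1-\rho*$ gains $CK^{-2}$. As $K^{-2n}\le r^{-2}$, the last term contributes $\prec\lambda^2K^2$ to $(A_\mu b,\tilde y_t)$ on $\mathcal R\cap\mathcal A_t$. Also, $\tilde b$ is supported in $x_0+Q(5r)$, and
$$
\ell^2\tilde b=b+O_\prec(\lambda r^{1/2}K^{-2}),\qquad|\tilde b|_1\prec\lambda r^{3/2}K^2 .
$$
Summing (4.4) against $\tilde b$ gives
$$
\mathbb E\big[1_{\mathcal R}(A_\mu b,\tilde y_t)\big]=\kappa_r(b,-\Delta v_t)+O_\prec(\lambda r^{3/2}S)+O(\lambda^2L^C\pi_0).
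$$
Integrating in $t$ produces the main term. It remains to compare the two errors with $e_r\lambda^2r^2$:
$$
\frac{\lambda r^{3/2}S}{e_r\lambda^2r^2}=\ell^\alpha K^{-0.481},\qquad\frac{K^2M_r^2r}{e_r\lambda^2r^2}\lesssim r^{2\gamma+2\sigma-0.001}.
$$
Both are smaller than $r^{-\gamma/3}$ by a power of $r$. ∎

**Corollary 4.3.** $|\kappa_L-\kappa_{L/2}|\lesssim L^{-\gamma/3}e_L$.

*Proof.* Let $b$ be a smooth bump of height $\lambda L^{1/2}$ supported in $Q(L)$, so that $|\nabla b|_2^2\asymp\lambda^2L^2$. We compute $\mathbb E\,U_0(w_{\le L}+b)-\mathbb E\,U_0(w_{\le L})$ in two ways.

Proposition 4.2 with $r=L$ and $v_0=0$ gives the main term $\frac12\kappa_L|\nabla b|_2^2$. Next apply it with $r=L/2$ and $v_0=w_L$, conditionally on $w_L$. The cross term has mean zero, so after averaging the main term is $\frac12\kappa_{L/2}|\nabla b|_2^2$. The irregularity terms are controlled by (3.6). ∎

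## 5. Improving the height bound

Fix a tame $v$ and let $w=w_{\le L}+v$. Reveal the variables $\xi_r(x)$ in decreasing order of scale. At scales $r>r_*$, reveal one cube of side $r$ at a time. At the remaining scales, reveal one site at a time. Call this filtration $(\mathcal F_i)$.

For admissible $f$, let $d_i$ be the martingale increments of $U_f(w)$. Put
$$
\Theta=1_{\{w\text{ irregular}\}}+\Xi^41_{\{\Xi>\log L\}},\qquad\Theta_i=\mathbb E[\Theta\mid\mathcal F_i].
$$

**Lemma 5.1.** *There are deterministic $c_i$, independent of $f$ and $v$, with*
$$
d_i^2\le c_i^2+\lambda^4L^C(\Theta_i+\Theta_{i-1}).
$$
*For $L^{0.99}\le R\le L$, the sum of $c_i^2$ over the steps of scale at most $R$ is $\prec\lambda^4L^3R^{0.962}$.*

*Proof.* Let $w'$ be obtained by resampling the variables of step $i$, and let $b=w'-w$. Then $d_i=\mathbb E[U_f(w)-U_f(w')\mid\mathcal F_i]$. The resampled version of $\Theta$ has conditional expectation $\Theta_{i-1}$. The crude bounds handle the cases where the relevant Gaussian quantities exceed $\log L$.

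Consider a step of scale $2r>r_*$. Condition on all variables of scale greater than $r$, including the resampled ones. Proposition 4.2 and (III) give the claim with $c_i\prec e_r\lambda^2r^2$. There are $\prec(L/r)^3$ such steps, so together they contribute $\prec\lambda^4L^3r^{0.962}$.

Consider a single-site step. Lemma 2.3 gives $|A_{1/r_*}b|_1\prec\lambda$ and $(b,A_mb)\prec\lambda^2$. If $w$ is regular, then by (3.4),
$$(F,b)=(G_{1/r_*}F,A_{1/r_*}b)\prec\lambda W_{r_*}.$$
Applying (2.6) at both $w$ and $w'$ gives the claim with $c_i\prec\lambda W_{r_*}$. These steps contribute $\prec\lambda^4L^{3.882}$, which is smaller than the stated bound. ∎

Take $R=L$ and use (3.6). We get
$$\operatorname{Var}U_0(w)\prec\lambda^4L^{3.962}=(e_L\lambda^2L^2)^2 .$$
This proves **(II) at scale $\bar L$**.

For a sufficiently large absolute constant $C_2$, define
$$
\mathcal D=\Big\{\max_i\mathbb P(w\text{ irregular}\mid\mathcal F_i)>L^{-C_2}\Big\}.
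$$
Off $\mathcal D$, the field $w$ is regular.

**Proposition 5.2.** *There are at most $L^4$ deterministic vectors $\zeta$, independent of $v$ and of norm at most $1$, such that, up to a negligible event,*
$$
\{Z_L(w)>W_L/2\}\subset\bigcup_\zeta\{\xi+\zeta\in\mathcal D\}.
$$

*Proof.* Let $R$ be a scale comparable to $L^{0.995}$, and put
$$X_f(\xi)=U_f(w)-\mathbb E[U_f(w)\mid(\xi_r)_{r>R}].$$

*Concentration.* We use the following inequality [BT, Theorem 2.1]. If $X=\sum d_i$ is a square-integrable martingale and $\mathcal V=\sum(d_i^2+\mathbb E[d_i^2\mid\mathcal F_{i-1}])$, then
$$\mathbb P(|X|\ge u,\ \mathcal V\le V)\le2e^{-u^2/(2V)} .$$
Apply Doob's inequality to the second term of $\Theta$. Lemma 5.1 then gives $\mathcal V\prec\lambda^4L^{3.9572}$, off $\mathcal D$ and off one negligible event that does not depend on $f$. Outside these events, for each $f$, the bound
$$
|X_f|\le\lambda^2L^{1.979}=W_L^2L^{0.999} \tag{5.1}
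$$
fails with probability at most $\exp(-L^{0.0005})$.

*A net of forces.* Tile $\mathbb T_L$ by cubes of side comparable to $L^{1-10\sigma}$. Let $\mathcal N$ be the set of admissible forces that are constant on these cubes and take values in $M_LL^{-3}\mathbb Z$. Then $\log|\mathcal N|\prec L^{0.0003}$. So (5.1) holds for all $f\in\mathcal N$, off $\mathcal D$ and a negligible event.

Given an admissible $f$, obtain $f'\in\mathcal N$ by averaging on the cubes and rounding towards $0$. If $w$ is regular, (3.3) shows that $y$ oscillates by $\lesssim W_LL^{-4.7\sigma}$ on each cube, for every force between $f$ and $f'$. The gradient of $U$ in the force is $y$, so
$$
|U_f(w)-U_{f'}(w)|\prec LM_LW_LL^{-4.7\sigma}=W_L^2L^{1-3.7\sigma}. \tag{5.2}
$$

*Shifts.* Let $\rho_x$ be the uniform probability on $x+Q(L^{1-2\sigma})$. Put $b_x=G_m\rho_x$ and $t=W_LL^{1-3\sigma}$. By Fourier transform,
$$(b_x,A_mb_x)\lesssim L^{-1+2\sigma},\qquad|b_x|_2\lesssim L^{1/2}.$$
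By (CM), we can add $\pm tb_x$ to $w$ by translating $(\xi_r)_{r\le R}$ by a vector $\zeta$ with
$$
|\zeta|_2\lesssim\lambda^{-1}t\big(|\rho_x|_2+R^{-2}L^{1/2}\big)\lesssim L^{-3\sigma}.
$$
These vectors, together with $0$, are the ones in the statement.

Suppose that no $\xi+\zeta$ lies in $\mathcal D$, and discard the translates of the negligible events. The translations leave the scales above $R$ unchanged. Hence
$$U_{f'}(w\pm tb_x)-U_{f'}(w)=X_{f'}(\xi+\zeta)-X_{f'}(\xi).$$
By (5.1) and (5.2), $U_f(w\pm tb_x)-U_f(w)\prec W_L^2L^{1-3.7\sigma}$ for all admissible $f$. Now (2.6) gives
$$
(\rho_x,y-G_mf)=(F,b_x)\prec\frac{W_L^2L^{1-3.7\sigma}}t+tL^{-1+2\sigma}\lesssim W_LL^{-0.7\sigma}.
$$
By (3.3) and (2.2), $y-G_mf$ oscillates by $o(W_L)$ on the support of $\rho_x$. Therefore $Z_L(w)\le W_L/2$. ∎

## 6. Improving the probability bound

Proposition 5.2 alone gives a worse failure probability than (I). We recover (I) by showing that a failure can almost always be removed by resampling a few variables.

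Call a variable $\xi_r(x)$ *small* if $r\le r_0$, and *large* otherwise. Call an event *$(n,q)$-rare* if it is contained in the union of a negligible event and at most $n$ events $B_j$ with these two properties:

* $B_j$ depends only on the large variables and on a deterministic set $I_j$ of at most $r_0^4$ small variables;
* for every value of the large variables, $B_j$ has conditional probability at most $q$.

All scales $L$ under consideration exceed $r_0$, so "negligible" has the same meaning for all of them.

**Lemma 6.1.** *If $p$ is a large enough absolute constant, then for tame $v$ the event $\{Z_{\bar L}(w_{\le\bar L}+v)>W_{\bar L}/2\}$ is $(n,q)$-rare, with $n\le\bar L^C$ and $nq\le1/\bar L$.*

*Proof.* We prove rarity of the corresponding events on $\mathbb T_L$ successively, for $r_0<L\le\bar L$. The sets $I_j$ will not depend on $v$, and the events will be jointly measurable in $v$.

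By Lemma 3.2, up to a negligible event, irregularity implies one of at most $L^4$ events
$$
\{\text{the background of }w^{r,x}\text{ is tame, and }x\text{ is not $r$-good}\},\qquad r_*\le r\le r^*. \tag{6.1}
$$
If $r\le r_0$, this event involves at most $r_0^4$ small variables. It is $(1,\bar L^{-p/200})$-rare by (I). If $r>r_0$, the background depends only on large variables, and the event inherits the rarity already proved on $\mathbb T_r$.

Suppose all the events (6.1) are $(n,q)$-rare. Then irregularity is $(n',q)$-rare with $n'=L^4n$. Let $B_j$ be the events in this cover. By Doob's inequality, $\mathcal D$ is covered by a negligible event and the events
$$
B_j^*=\Big\{\max_i\mathbb P(B_j\mid\mathcal F_i)>\frac{L^{-C_2}}{2n'}\Big\}.
$$
Each $B_j^*$ depends only on the large variables and on $I_j$. The filtration reveals the large variables first. So Doob's inequality bounds the conditional probability of $B_j^*$ by $2n'L^{C_2}q$.

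A translation by $\zeta$ preserves the sets $I_j$ and replaces a probability bound $q'$ by $2\sqrt{q'}$. By Proposition 5.2, the event $\{Z_L>W_L/2\}$ is therefore
$$\big(\bar L^8n,\ \bar L^C\sqrt{nq}\big)\text{-rare}.$$

The step at scale $L$ uses only scales at most $L^{1-\alpha}$. Since $r_0\asymp\bar L^{1/100}$, the depth of the recursion is bounded by an absolute constant. We end with $n\le\bar L^C$ and $q\le\bar L^{C-p/C}$, where $C$ does not depend on $p$. Now choose $p$ large. ∎

We can now prove **(I) at scale $\bar L$**. Use the cover from Lemma 6.1 and keep the large variables fixed. As long as some $B_j$ occurs, take the first such $j$ and resample the variables in $I_j$.

Fix a deterministic sequence $j_1,\dots,j_k$, and resample $I_{j_1},\dots,I_{j_k}$ in turn. The event that $B_{j_i}$ holds just before step $i$ depends only on the values discarded at that step. So these $k$ events are conditionally independent given the large variables. The procedure therefore makes $p+1$ or more steps with probability at most
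$$(nq)^{p+1}\le\bar L^{-p-1}.$$

For each deterministic sequence, the resampled configuration has the law of $\xi$. There are polynomially many sequences of length at most $p$. So, except with negligible probability, all the resulting configurations avoid the negligible part of the cover and have $|\xi|_\infty\le\log\bar L$.

Hence, with probability at least $1-\bar L^{-p}$, we can reach a configuration with $Z_{\bar L}\le W_{\bar L}/2$ by changing at most $pr_0^4$ small variables, each by $O(\log\bar L)$.

Each such change adds to $w$ a function $b$ with $|b|_1\prec\lambda r_0^2$. By Lemma 2.2(c), the total change in $Z_{\bar L}$ is
$$\prec p\,(1+\lambda)\bar L^{2/5}r_0^6\le p\,(1+\lambda)\bar L^{0.46}.$$
By (2.1), this is less than $W_{\bar L}/2$. So the original configuration has $Z_{\bar L}\le W_{\bar L}$, which proves (I).

## 7. The initial scales and the choice of $a$

Let $L_0=s^{200}$. Suppose that $|a-1|\le2e_{L_0}$ and $s\le r\le L_0$. By (2.1), $\theta r^2\le\lambda$.

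On $\mathbb T_r$, the oscillation of $w_{\le r}+v$ is $\prec\lambda r^{1/2}\Xi$ for tame $v$. Also
$$\mathring A_m^{-1}-G_m=(1-a)\Delta\mathring A_m^{-1}G_m .$$
So (2.7) gives
$$
Z_r(w_{\le r}+v)\prec|a-1|\lambda r^{1/2}\Xi+\theta r^2\lesssim e_r\lambda r^{1/2}\Xi .
$$
This proves (I).

For $f=0$, the Gaussian Poincaré inequality and Lemma 2.3 give
$$
\operatorname{Var}U_0\lesssim\lambda^2\,\mathbb E|G_mF|_2^2=\lambda^2\,\mathbb E|y|_2^2\prec(e_r\lambda^2r^2)^2 .
$$
This proves (II).

By (2.7) again,
$$\Psi(u)=(1-a)\,\rho*\mathring A_\mu^{-1}\Delta u(0)+\mathbb E\,\mathcal E(w_{\le\ell}+u)$$
for a function $\mathcal E$ with $|\mathcal E|\le\theta\ell^2$. Differentiate in the direction $\mathcal L_\ell|x|^2$. Use (2.2) for the first term and (CM) for the second. This gives
$$
\kappa_r=(a-1)(1+o(1))+O_\prec(\theta\ell^{3/2}/\lambda).
$$
Here $\theta\ell^{3/2}/\lambda\le L_0^{-1/2}$. Hence
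$$|\kappa_r-(a-1)|\le e_{L_0}/1000\qquad(s\le r\le L_0).$$

By continuity, there is a closed interval of values of $a$ on which $|\kappa_{L_0}|\le e_{L_0}$, with $\kappa_{L_0}$ equal to $-e_{L_0}$ and $e_{L_0}$ at the two endpoints. On it, $|\kappa_r|\le1.002\,e_{L_0}\le e_r$ for $s\le r<L_0$.

Now suppose we have a closed interval on which (I)–(III) hold up to scale $\bar L/2$, with $\kappa_{\bar L/2}$ equal to $-e_{\bar L/2}$ and $e_{\bar L/2}$ at the endpoints. Sections 5 and 6 give (I) and (II) at scale $\bar L$ throughout this interval.

Since $e_{\bar L/2}=2^{0.019}e_{\bar L}$, Corollary 4.3 shows that $\kappa_{\bar L}<-e_{\bar L}$ at one endpoint and $\kappa_{\bar L}>e_{\bar L}$ at the other. So there is a closed subinterval with the same properties at scale $\bar L$.

Any $a$ in the intersection of these nested intervals satisfies Proposition 2.4. ∎

## 8. Proof of Theorem 1

Fix $a$ from Proposition 2.4. Let $L$ be the least scale at least $C_3N$, for a large absolute constant $C_3$. Let $m=1/L$, and let $r^*$ be as before. Below, $N$ is large in terms of $\lambda$ and $\min(\beta,1)$ only.

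**A regular reference surface.** On $\mathbb Z^3$, put $w_>=\sum_{r>r^*}(w_r-w_r(0))$. By Lemma 2.3, we may realize the disorder as
$$\lambda\eta=-a\Delta(w_{\le r^*}+w_>).$$
Let $N'=N+\lceil N^{1-\alpha/10}\rceil$. Let $h$ be harmonic in $\Lambda_{N'}$ and equal to $w_>$ on its boundary. Let $\chi$ be a smooth cutoff at scale $N'-N$, equal to $1$ on $\Lambda_{N+2}$ and supported in $\Lambda_{(N+N')/2}$. Set $v=\chi\,(w_>-h)$.

Off a negligible event, on $Q(2N)$,
$$w_>\prec\lambda N^{1/2},\qquad|\nabla^kw_>|\lesssim\lambda(r^*)^{1/2-k}\log N\quad(k=1,2,3).$$
Interior estimates for harmonic functions give $\nabla^kh\prec\lambda N^{1/2}(N'-N)^{-k}$ on the support of $\chi$. It follows that $\|v\|_{r^*}\lesssim\log L$.

View $v$ as a function on $\mathbb T_L$, and periodize the variables of scale at most $r^*$. These variables are independent of $v$. By (3.6), $w=w_{\le r^*}+v$ is regular with probability at least $1-N^{-20}$. Also $-a\Delta w=\lambda\eta$ in $\Lambda_N$.

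We next compare $w$ with $u_N$. The function $w_{\le r^*}+w_>-h-\frac\lambda au_{N'}$ is harmonic in $\Lambda_{N'}$. Off a negligible event, its boundary values are $\prec\lambda(r^*)^{1/2}$.

For $x\in\partial\Lambda_N$, comparison with a half-space bounds the Green function of $\Lambda_{N'}$ at $(x,x')$ by
$$C\min\big\{(1+|x-x'|)^{-1},\,(N'-N)(1+|x-x'|)^{-2}\big\}.$$
Hence $\operatorname{Var}u_{N'}(x)\lesssim N'-N$. By the maximum principle, off a negligible event,
$$
w-\frac\lambda au_N\prec\lambda N^{1/2-\alpha/20}\qquad\text{on }\Lambda_N\cup\partial\Lambda_N. \tag{8.1}
$$

**Removing the mass.** Fix a disorder for which $w$ is regular, (8.1) holds, and $w\prec\lambda N^{1/2}$. Let $\tilde\phi$ be the model on $\mathbb T_L$ with force $f=m^2M_L1_{\Lambda_N}$. For $C_3$ large,
$$0\le G_mf\le C(N/L)^2M_L\le M_L/4 .$$
By (3.2) and Lemma 2.2(b), $|\tilde\phi-w|_\infty\le M_L/2$ with thermal probability at least $1-L^{-100}$.

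Put $Y=\lfloor w+M_L\rfloor$. By (2.5), at heights up to $Y$ in $\Lambda_N$, the potentials of $\tilde\phi$ have derivative at most $-\lambda\eta$. This is the derivative of the potentials of the original model.

Let $k_0=\lceil M_L+\max_{\partial\Lambda_N}|w|\rceil$. For each integer $k\ge k_0$, apply Lemma 2.1(a) to $\phi-k$ and $\tilde\phi$. Writing $\mathbf P$ for thermal probability, we get
$$
\mathbf P(\phi\le Y+k-1\mid\phi\le Y+k)\ge1-L^{-100}. \tag{8.2}
$$

The single-site argument of Lemma 2.2(a) also applies in $\Lambda_N$ with zero mass, for every external field. It gives $|\langle\phi\rangle-\lambda u_N|\lesssim N^2$. Then (2.4), with $j=\pm\delta_x$, gives
$$
\mathbf P\big(|\phi_x-\lambda u_N(x)|>CN^2+t/\beta\big)\le2e^{-t}. \tag{8.3}
$$
Multiply (8.2) over $k_0\le k\le N^3$, and use (8.3) to bound $\mathbf P(\phi\le Y+N^3)$ from below. We find that $\phi\le Y+k_0$ with thermal probability at least $1-N^{-20}$. The lower bound is symmetric. Together with (8.1), this proves (1.1) with $\varepsilon=10^{-8}$.

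**Zero temperature.** All the estimates are uniform in $\beta\ge1$. Let $\beta\to\infty$ along a sequence on which $a$ converges. For fixed $N$, the Gibbs measure converges to the ground state. So (1.1) holds for $\beta=\infty$.

**The limits.** Expand the Gaussian field $u_N$ in the sine basis. This shows that its rescaled covariances converge to $\int\mathcal G(x,y)\mathcal G(x',y)\,dy$, and that $\mathbb E(u_N(x)-u_N(x'))^2\lesssim|x-x'|$. By Kolmogorov's criterion, $N^{-1/2}u_N$ converges in law in the uniform norm. By (1.1), so does $N^{-1/2}\phi$, with the extra factor $\lambda/a$.

Finally, by (8.3) and Cauchy–Schwarz, the exceptional event in (1.1) contributes $o(1)$ to $\mathbb E\langle\phi_0^2\rangle$. This gives the convergence of the second moment. ∎

## 9. Proof of Proposition 2

Write $u_N=G\eta$, where $G$ is the Dirichlet Green function of $\Lambda_N$. Let $q\in\mathbb Z^{\Lambda_N}\setminus\{0\}$. Since $q=-\Delta Gq$, we have $|Gq|_\infty\ge1/(4d)$. So some coordinate of $2\pi\lambda Gq$ lies outside $[-1,1]$. By independence,
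$$
\mathbb E\exp\big(2\pi\mathrm i\lambda(q,u_N)+\mathrm it\,u_N(0)\big)=0
$$
for all small $t$. Differentiating at $t=0$ gives
$$\mathbb E\big[u_N(0)e^{2\pi\mathrm i\lambda(q,u_N)}\big]=0 .$$
This also holds for $q=0$, since $\eta$ is centred. Hence $\mathbb E[u_N(0)\mid\lambda u_N\bmod1]=0$.

The field $\psi=\phi-\lambda u_N$ has weight $e^{-\beta|\nabla\psi|_2^2/2}$ on $\mathbb Z^{\Lambda_N}-\lambda u_N$. Its thermal law therefore depends only on $\lambda u_N\bmod1$. So the cross term vanishes, and
$$
\mathbb E\langle\phi_0^2\rangle=\lambda^2\,\mathbb E\,u_N(0)^2+\mathbb E\langle\psi_0^2\rangle\ge\lambda^2\,\mathbb E\,u_N(0)^2 .\qquad∎
$$

An example of such a law is the density proportional to $x^{-4}\sin^4(x/4)$.
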